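\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\h}{\mathrm{h}}
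\newcommand{\Pext}{P_{\mathrm{ext}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Control of Three Dimensional Viscous Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations with a free surface and surface tension, in a periodic layer over a flat slip bottom. The only control is an exterior pressure applied above an arbitrarily small open set. We prove global approximate controllability in any positive time, by smooth controls and along smooth solutions, with no restriction on the size or the vorticity of the initial and final states. More generally, every smooth incompressible motion of the layer is a limit of controlled flows. We first let the pressure act on the whole surface, and drive into the fluid a comb of thin air needles which forces it to follow a prescribed velocity. We then replace this pressure by the radiation pressure of short localized pulses.
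\end{abstract}

\maketitle

\section{Introduction}

Let $\M=\T^2\times\R$, with coordinates $(x,y)$. A viscous incompressible fluid fills the region $\Omega_t\subset\M$ between the bottom $\{y=0\}$ and a free surface $\Sigma_t$. Its velocity $u=(u_\h,u_3)$ and its pressure $p$ satisfy
\begin{equation}\label{eq:NS}
\begin{cases}
\pt u+u\cdot\nabla u-\nu\Delta u+\nabla p=-g e_y,\quad \dv u=0 & \text{in }\Omega_t,\\
(2\nu\D u-p)n=(\sigma H-\Pext)n,\quad V_n=u\cdot n & \text{on }\Sigma_t,\\
u_3=0,\quad \partial_y u_\h=0 & \text{on }\{y=0\}.
\end{cases}
\end{equation}
Here $\nu>0$, $\sigma>0$ and $g\in\R$ are the viscosity, the surface tension and the gravity, and $\D u$ is the symmetric part of $\nabla u$. We denote by $n$ the outer normal, by $V_n$ the normal velocity of $\Sigma_t$, and by $H$ its mean curvature, which equals $\dv(\nabla\eta/\sqrt{1+|\nabla\eta|^2})$ on the graph of $\eta$. We ask which flows can be produced by an exterior pressure $\Pext$ that acts on a small part of the surface.

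\begin{definition}
A \emph{state} is a pair $(\eta,u)$, where $\eta\in C^\infty(\T^2)$ is positive and $u$ is a divergence free field, smooth on the closure of $\Omega(\eta)=\{0<y<\eta(x)\}$, with $u_3=0$ on the bottom. A \emph{motion} is a smooth one parameter family of states which satisfies the kinematic condition $V_n=u\cdot n$. No dynamical equation is imposed on a motion.
\end{definition}

Velocities on different domains are compared after extension by zero.

\begin{theorem}\label{thm:main}
Let $\omega\subset\T^2$ be a non-empty open set, and let $T>0$, $\eps>0$. Let $(\eta_0,u_0)$ and $(\eta_1,u_1)$ be two states with $\int\eta_0=\int\eta_1$. Then there exists $\Pext\in C_c^\infty(]0,T[\times\omega\times\R)$ such that
\begin{enumerate}[nosep]
\item the solution of \eqref{eq:NS} with initial state $(\eta_0,u_0)$ exists on $[0,T]$ and is smooth for $t>0$;
\item $\Sigma_T$ is the graph of a function $\eta(T)$, and
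\[
\|\eta(T)-\eta_1\|_{C^1}+\|u(T)-u_1\|_{L^2}<\eps .
\]
\end{enumerate}
Moreover, given any motion $(\eta_*,u_*)$ on $[0,T]$ which joins these two states, $\Pext$ can be chosen so that in addition
\begin{equation}\label{eq:track}
\sup_{0\le t\le T}\big|\Omega_t\,\triangle\,\Omega(\eta_*(t))\big|+\int_0^T\|u-u_*\|_{L^2}\,dt<\eps .
\end{equation}
\end{theorem}

\begin{remark}
The condition $\int\eta_0=\int\eta_1$ is the conservation of volume. One cannot take $\eps=0$, since $u(T)$ is real analytic in the interior of $\Omega_T$ whatever the control is \cite{Kahane}.
\end{remark}

\begin{remark}
Both the viscosity and the nonlinearity are needed. If $\nu=0$, irrotational flows remain irrotational under any $\Pext$. In the linearization of \eqref{eq:NS} at rest, the vertical vorticity solves a heat equation with homogeneous Neumann conditions, in which $\Pext$ does not appear.
\end{remark}

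\begin{remark}
Solutions are understood in the class of Section~\ref{sec:reform}, where they are unique. At intermediate times $\Sigma_t$ is a smooth embedded surface but in general not a graph, which is why $\Pext$ depends on $y$. We obtain no bound on the size of the control, and we do not treat a no-slip bottom.
\end{remark}

\subsection{Previous Works}

The control of the full water wave system by a localized pressure began with Alazard, Baldi and Han-Kwan \cite{ABH}, who proved local exact controllability for two dimensional irrotational gravity-capillary waves. Zhu \cite{Zhu} extended this to higher dimensions, under the geometric control condition on $\omega$. Recent works treat hydroelastic waves \cite{WY}, and variable bottoms or constant vorticity \cite{HP}. For stabilization see \cite{Alazard,DZ}. These works are inviscid, and their controllability results concern small data and leave the vorticity unchanged.

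In a fixed domain with slip conditions, global controllability of the Navier--Stokes equations was obtained by Coron \cite{Coron}, by Coron, Marbach and Sueur \cite{CMS}, and for smooth solutions by Liao, Sueur and Zhang \cite{LSZ}. Kolumb\'an \cite{Kolumban} controls an immersed rigid body. There the control is a vector valued body force, or lets fluid pass through the boundary, so that vorticity can be flushed out and injected. In \eqref{eq:NS} the control is a single scalar function on a material surface. The Cauchy problem for viscous surface waves is classical, see \cite{Beale,Shibata}, but we know of no published controllability result for \eqref{eq:NS}.

Several of our tools are borrowed. That many thin obstacles drag a fluid with them is known from homogenization theory \cite{CM,Allaire}. The use of large fast controls to exploit a quadratic term goes back, for fluids, to Agrachev and Sarychev \cite{AS}. Runge approximation by potential flows was used by Glass and Horsin \cite{GH}, and was combined with impulsive controls by Glass, Kolumb\'an and Sueur \cite{GKS} to steer a rigid body. What seems new is to build the obstacles out of the free surface itself, while keeping a large three dimensional flow smooth.

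\subsection{Outline of Paper}

Section~\ref{sec:strategy} splits the problem into two statements. Section~\ref{sec:reform} sets up the Cauchy theory in Lagrangian coordinates. The two statements are proved in Sections~\ref{sec:comb} and~\ref{sec:local}, and are combined in Section~\ref{sec:end}. Appendix~\ref{app} states the two known results on parabolic problems that we use.

\section{Strategy of Proof and Some Notations}\label{sec:strategy}

We call a solution of \eqref{eq:NS} with $\Pext=0$ \emph{unforced}. We write $\|\cdot\|$ for the $L^2$ norm of a function, and $A\lesssim B$ if $A\le CB$ with $C$ independent of the small or large parameter under consideration. We fix $\chi\in C^\infty(\R;[0,1])$ equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$.

\subsection{Unconstrained Pressure}

We first forget the constraint on the support of $\Pext$.

\begin{theorem}\label{thm:comb}
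Let $T_0<T_1<T_2<T$ and $\eps>0$. Let $(\eta,U)$ be a motion on $[T_0,T]$ which is an unforced solution on $[T_0,T_1]$ and on $[T_2,T]$. Then there is a smooth solution $(\Omega_t,u)$ of \eqref{eq:NS} on $[T_0,T]$, with some smooth $\Pext$, which coincides with this motion for $t$ near $T_0$ and satisfies
\[
\Omega_T=\Omega(\eta(T)),\qquad \sup_t\big(|\Omega_t\,\triangle\,\Omega(\eta(t))|+\|u-U\|\big)<\eps .
\]
\end{theorem}

With such a pressure we may prescribe $\Omega_t$, solve the Navier--Stokes equations there with the slip condition, and read $\Pext$ off the normal stress. We push down from the surface a lattice of needles of spacing $\ell$ and radius $r=\ell^K$, we let the flow of $U$ carry them, and we withdraw them at the end. The field $u-U$ is tangent to the needles. Since no non-zero constant planar vector is tangent to a circle, a Poincar\'e inequality makes the transverse components of $u-U$ small. Incompressibility does the same for the last component.

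\subsection{Radiation Pressure}

We then localize the control.

\begin{theorem}\label{thm:local}
Let $(\Omega^*_t,u^*)$ be a smooth solution of \eqref{eq:NS} on $[T_0,T]$, with a smooth exterior pressure of arbitrary support, which is unforced for $t$ near $T_0$. For every $\eps>0$ there is $\Pext\in C_c^\infty(]T_0,T[\times\omega\times\R)$ such that the solution with the same data at $T_0$ exists and is smooth on $[T_0,T]$, and
\[
\sup_t\|X(t)-X^*(t)\|_{C^1}+\int_{T_0}^T\|u-u^*\|\,dt+\|u(T)-u^*(T)\|<\eps ,
\]
where $X$ and $X^*$ are the flows of $u$ and $u^*$ issued from $T_0$.
\end{theorem}

A pulse of size $\lambda^3$ and duration $\lambda^{-2}$ above $\omega$ creates a potential flow of size $\lambda$ in the whole fluid, and then cancels it. What remains as $\lambda\to\infty$ is the impulse of the Bernoulli pressure $|\nabla\phi|^2$, where $\phi$ is the potential. By Runge approximation this is an almost arbitrary function on the surface, up to an irrelevant constant. A splitting scheme then reproduces any smooth pressure.

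\section{Reformulation of Problem}\label{sec:reform}

\subsection{Lagrangian Coordinates}

We reflect the fluid across the bottom, with $u_\h$, $p$, $\Pext$ even in $y$ and $u_3$ odd. By the slip condition, the reflected flow solves the equations across $\{y=0\}$, and the whole boundary of the doubled domain is free. Let $G(y)$ be smooth and even, with $G=g|y|$ near that boundary. Put $P=\Pext+G$ and $\varpi=p+g|y|-P$. Then
\[
\pt u+u\cdot\nabla u-\nu\Delta u+\nabla\varpi=-\nabla P,\qquad (2\nu\D u-\varpi)n=\sigma Hn .
\]
The values of $P$ away from the boundary only affect $\varpi$. By the uniqueness proved below, symmetric data and an even $P$ give a symmetric solution, hence a solution of \eqref{eq:NS}.

Let $\cD\subset\M$ be a smooth bounded connected domain with boundary $\Gamma$. We describe the flow by embeddings $X(t):\overline\cD\to\M$, with $v=\pt X$. A subscript $X$ denotes the pull-back of an Eulerian operator or quantity, for instance $\nabla_X=(\nabla X)^{-\top}\nabla$. Let $\kappa(X)$ be the mean curvature of $X(\Gamma)$, viewed as a function on $\Gamma$. We treat $k=\kappa(X)$ as an unknown, and set $\bv=(v,\varpi,k)$,
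\[
\cL(X)\bv=
\begin{pmatrix}
\pt v-2\nu\dv_X\D_Xv+\nabla_X\varpi\\
\dv(\adj(\nabla X)v)\\
\big(\nabla X^\top(\D_Xv)n_X\big)_{\tan}\\
\varpi+\sigma k-2\nu\, n_X\cdot(\D_Xv)n_X\\
\pt k-\kappa'(X)v
\end{pmatrix},
\qquad
\cF_P(X,\bv)=\cL(X)\bv+\begin{pmatrix}(\nabla P)(t,X)\\0\\0\\0\\0\end{pmatrix}.
\]
The last three rows live on $\Gamma$. By Piola's identity the second row equals $\det(\nabla X)\dv_Xv$. The system becomes $\cF_P(X,\bv)=0$, $\pt X=v$, and it is invariant under changes of labels.

\subsection{Function Spaces}

We write $W^s=W^{s,6}$ and fix
\[
q=16/15 .
\]
Time integrability this close to $1$ allows initial velocities which satisfy no boundary condition. Let $I$ be an interval with $|I|\le1$ and left end $0$. The space $\E=\E(I)$ consists of the triples with
\[
v\in W^{1,q}L^6\cap L^qW^2,\qquad \varpi\in L^qW^1,\qquad k\in W^{1,q}W^{-1/6}(\Gamma)\cap L^qW^{5/6}(\Gamma).
\]
Its norm includes the norms of $v(0)\in B^{1/8}_{6,q}$ and $k(0)\in B^{-5/48}_{6,q}(\Gamma)$. It therefore bounds $(v,k)$ in $C(I;B^{1/8}_{6,q}\times B^{-5/48}_{6,q})$, uniformly in $I$.

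Let $\G$ be the space of functions whose extension by zero outside $I$ lies in $H^{1/2}_q(\R;L^6)\cap L^q(\R;W^1)$. Since $1/2<1/q$, multiplication by the indicator of an interval is bounded on this space, uniformly in the interval \cite{MV}. The space $\F$ of right hand sides has the norm
\[
\|f_1\|_{L^qL^6}+\|f_2\|_\G+\|\pt f_2\|_{L^qW^{-1}}+\|f_3\|_{\G|_\Gamma}+\|f_4\|_{L^qW^{5/6}}+\|f_5\|_{L^qW^{-1/6}},
\]
where $\G|_\Gamma$ is the space of traces with the quotient norm. Finally, we set
\[
\|X\|_\X=\|X(0)\|_{W^2}+\|\pt X\|_{L^1W^2}+\|\pt\nabla X\|_{L^qL^\infty}.
\]

\begin{lemma}\label{lem:L}
Let $X_*$ be a smooth time independent embedding. The map $X\mapsto\cL(X)$ is smooth from an $\X$-ball around $X_*$ to the bounded operators $\E\to\F$, with radius and bounds independent of $I$. Moreover,
\begin{equation}\label{eq:X}
\Big\|\int_0^tv\Big\|_\X\lesssim|I|^{1/16}\|\bv\|_\E .
\end{equation}
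\end{lemma}

\begin{proof}
The coefficients of the first four rows are smooth functions $m$ of $\nabla X$. Since $W^1\subset L^\infty$ is an algebra, $m$ depends smoothly on $X$ in $W^{1,1}W^1\cap W^{1,q}L^\infty$. This settles rows one and four. The formula $m(t)=m(0)+\int1_{t>s}\,\partial_sm(s)\,ds$ shows that $m$ is a multiplier of $\G$, and $\nabla v\in\G$ by the mixed derivative theorem. This gives the $\G$ bounds for rows two and three. The time derivative of row two is the divergence of $\adj(\nabla X)\pt v+(\pt\adj\nabla X)v\in L^qL^6$.

In local coordinates on $\Gamma$, $\kappa(X)$ is linear in the second derivatives of $X|_\Gamma$, which lie in $W^{-1/6}$. Its coefficients are smooth functions of the first derivatives, which lie in the algebra $W^{5/6}\subset C^{1/2}$, and these multiply $W^{-1/6}$. So $\kappa$ is smooth from $W^2$ to $W^{-1/6}(\Gamma)$, which settles row five. Estimate \eqref{eq:X} follows from H\"older's inequality and $\|\nabla v\|_{L^\infty}\lesssim\|v\|_{W^2}^{3/4}\|v\|_{L^6}^{1/4}$.
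\end{proof}

\subsection{Cauchy Problem}

A \emph{datum} is a triple $Y=(X,v,k)\in W^2\times B^{1/8}_{6,q}\times B^{-5/48}_{6,q}$, with $X$ an embedding, $\dv(\adj(\nabla X)v)=0$ and $k=\kappa(X)$. We denote the norm of this product by $|\cdot|$.

\begin{proposition}\label{prop:cauchy}
For every smooth embedding $X_*$ there is $\delta>0$ with the following property. For every smooth $P$ and every $R>0$ there are $\tau,C>0$ such that, if $|I|\le\tau$:
\begin{enumerate}[nosep]
\item Every datum with $\|X-X_*\|_{W^2}<\delta$ and $|(0,v,k)|\le R$ generates a unique solution with $\bv\in\E$, and $\|\bv\|_\E\le C$. It depends smoothly on any parameters on which the datum, $\nu$, $\sigma$ and $P$ depend smoothly.
\item Let $\|\bv_i\|_\E\le R$, $\pt X_i=v_i$ and $\|X_i(0)-X_*\|_{W^2}<\delta$ for $i=1,2$, and put $Y_i=(X_i,v_i,k_i)$. Then
\begin{equation}\label{eq:stab}
\sup_I|Y_1-Y_2|\le C\big(|Y_1(0)-Y_2(0)|+\|\cF_P(X_1,\bv_1)-\cF_P(X_2,\bv_2)\|_\F\big).
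\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Relabel so that $X_*=\id$. The operator $\kappa'(\id)v-(\Delta_\Gamma-1)(v\cdot n)$ has order zero, so its contribution is small when $I$ is short. By Theorem~\ref{thm:MR}, $\cL(\id)$ with prescribed initial values is then invertible, uniformly in $I$. Write the system as
\[
\cL(\id)\bv=(\cL(\id)-\cL(X))\bv-((\nabla P)(t,X),0,0,0,0),\qquad X=X(0)+\int_0^tv .
\]
If $\bv$ has the initial values of a datum, the right hand side satisfies the compatibility condition of Theorem~\ref{thm:MR}. By Lemma~\ref{lem:L}, on the ball of radius $R'$ of $\E$ this side is a smooth function of $\bv$ with Lipschitz constant $O(\delta+|I|^{1/16}(1+R'))$. The contraction principle with parameters gives (1). The same bound, applied to $\cL(\id)(\bv_1-\bv_2)$, gives (2), and hence uniqueness in $\E$. The identity $k=\kappa(X)$ persists by row five.
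\end{proof}

All solutions below stay in the union of these balls $\|X-X_*\|_{W^2}<\delta(X_*)$. We may thus iterate Proposition~\ref{prop:cauchy} along them finitely many times.

\begin{lemma}\label{lem:smooth}
Consider such a solution, with $P$ smooth. If $X(0)$ is smooth and $v(0)$ is smooth near $\Gamma$, then the domain and the Eulerian velocity are smooth for $t>0$.
\end{lemma}

\begin{proof}
We use Angenent's parameter trick \cite{Angenent}. Let $\psi_s$, $s\in\R^2$, be the composition of the flows of two vector fields tangent to $\Gamma$ and supported near $\Gamma$. For $\mu$ near $1$, the map $X(\mu t,\psi_s(\cdot))$ solves the system with coefficients $\mu\nu$, $\mu^2\sigma$, $\mu^2P(\mu t,\cdot)$, and its datum is smooth in $(\mu,s)$. By Proposition~\ref{prop:cauchy} it is, for each $t$, a smooth function of $(\mu,s)$ with values in $W^2\subset C^1$. Hence, for $t>0$, $X$ is smooth in time with values in $W^2$, and $X|_\Gamma$ is smooth in all variables. So $u$ is a strong solution of the slip problem in a smoothly moving domain, and Proposition~\ref{prop:moving} applies.
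\end{proof}

\section{Control by Unconstrained Pressure}\label{sec:comb}

In this section we prove Theorem~\ref{thm:comb}, working in the half $\{y>0\}$. Let $\ell=2\pi/N$ with $N\to\infty$, and let $r=\ell^K$, where the constant $K\ge4$ will be chosen large. We write $A\preceq B$ if $A\lesssim\ell^{-C_0}B$ with an exponent $C_0$ \emph{independent of $K$}. In particular $|\log r|\preceq1$.

\subsection{Construction of Comb}

Extend $U_\h$ smoothly above the surface, and extend $U_3$ by integrating the equation $\dv U=0$. By Moser's theorem \cite{Moser} there is a diffeomorphism $\vartheta$ of $\T^2$ such that $(x,z)\mapsto(\vartheta(x),z\,\eta(T_0,\vartheta(x)))$ has constant Jacobian. Let $\Psi_t$ be the composition of this map with the flow of $U$. It is a smooth embedding of a slightly enlarged slab, it has constant Jacobian, and it maps $\T^2\times]0,1[$ onto $\Omega(\eta(t))$. We denote by $\zeta=1-z$ the depth in the slab.

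In $\R^2\times\R_\zeta$, with $\varrho=|x|$, fix a family of axisymmetric wells $\cW_s\subset\{\varrho\le2,\ 0<\zeta\le s\}$, $s\ge0$, such that:
\begin{itemize}[nosep]
\item $\{\zeta>0\}\setminus\cW_s$ is a smooth domain depending smoothly on $s$, and $\cW_0=\emptyset$;
\item the horizontal sections of $\cW_s$ are discs whose radius does not increase with $\zeta$;
\item for $s\ge3$, $\cW_s$ consists of a fixed lip in $\{\zeta\le1\}$, the cylinder $\{\varrho\le1,\ 1\le\zeta\le s-1\}$, and a fixed cap translated by $s$.
\end{itemize}
Let $\cV(s)$ be the volume of $\cW_s$. Choose $S_1\in]T_0,T_1[$, $S_2\in]T_2,T[$, and a smooth function $\chi_1$ with values in $[0,1]$, which vanishes near $T_0$ and $T$ and equals $1$ on $[S_1,S_2]$. Define $s(t)$ by
\[
\log(1+s(t))=\chi_1(t)\log\big(1+(1-2\ell)/r\big).
\]
Let $\beta$ be smooth and non-increasing, with $\beta=1$ on $[0,1/4]$ and $\beta=0$ on $[1/3,\infty[$. Around each point of $\ell\mathbb{Z}^2$ we remove from the slab the well $r\cW_{s(t)}$. To make up for the lost volume, we raise the top on the annulus $\ell/4\le\varrho\le\ell/3$ to
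\begin{equation}\label{eq:bump}
\zeta=r^3\cV(s(t))\,\frac{\beta'(\varrho/\ell)}{2\pi\varrho\ell}.
\end{equation}
These bumps have height and slope $O(r^2\ell^{-3})$. Call the resulting domain $D_t$, and set
\[
\Omega^\ell_t=\Psi_t(D_t)\subset\Omega_t^+=\Psi_t(\T^2\times]0,1+r[).
\]

\begin{lemma}\label{lem:geom}
There is a smooth divergence free field $b$ on $\Omega_t^\ell$, vanishing when $\dot s=0$, such that $a=U+b$ satisfies $a\cdot n=V_n$ on $\partial\Omega^\ell_t$, and
\begin{equation}\label{eq:b}
\|b\|_{L^\infty}\preceq1,\qquad \|b\|_{H^1}+\|\pt b\|\preceq r^{1/2}.
\end{equation}
Call an interval $I=[t',t'']$ \emph{$\Lambda$-regular} if $|I|\ge1/\Lambda$ and there is a smooth family of diffeomorphisms $\Xi_t:\Omega^\ell_{t'}\to\Omega_t^\ell$ such that, for $t\in I$ and $0\le j\le2$,
\[
\|(\nabla\Xi)^{-1}\|_{L^\infty}+\|\pt^j\Xi\|_{W^{1,\infty}}+\|\pt^j\nabla^2\Xi\|_{L^3}+\|\pt^j(a\circ\Xi)\|_{H^1}\le\Lambda .
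\]
For some $\Lambda\preceq1$, every interval of length $1/\Lambda$ is $\Lambda$-regular. For $T_1\le t\le S_2$, the interval $[S_1,t]$ is $\Lambda$-regular with $\Lambda\lesssim1$.
\end{lemma}

\begin{proof}
We work in the slab, around one well. For an axisymmetric function $\Phi$, the field $\curl\Phi=\varrho^{-1}(\partial_\varrho\Phi\,e_\zeta-\partial_\zeta\Phi\,e_\varrho)$ is divergence free. Require that $\Phi_s$ vanish on the axis, and that the normal component of $\curl\Phi_s$ be the normal velocity of the boundary of $\{\zeta>0\}\setminus\cW_s$ as $s$ varies. This prescribes $\Phi_s$ on that boundary, and gives the value $\cV'(s)/2\pi$ beyond its moving part. We extend $\Phi_s$ to a smooth function of $(s,\varrho^2,\zeta)$ which equals
\[
\frac{\cV'(s)}{2\pi}\,\chi\Big(\frac{\zeta-s}{\varrho}\Big)
\]
at distance at least $6$ from the point $(0,s)$, and which depends only on $(\varrho,\zeta-s)$ for $s\ge10$. Put
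\[
b_0=\curl\big[r^3\dot s\,\Phi_s(\varrho/r,\zeta/r)\,\beta(\varrho/\ell)\big].
\]
This field is supported in $\{\varrho\le\ell/3,\ \zeta\le1-\ell\}$. Its normal component is the normal velocity of $\partial D_t$, by construction on the well and by \eqref{eq:bump} on the bump. Let $b$ be the push-forward by $\Psi_t$ of the sum of these fields. Then $\dv b=0$ and $a\cdot n=V_n$.

Let $d$ be the distance to the tip $(0,rs)$, and let $\rho=\ell r(1+s)/(\ell+r(1+s))$. By the choice of $s(t)$, we have $r|\pt^js|\preceq\rho$ for $j\ge1$. Hence
\begin{equation}\label{eq:b0}
|\nabla^ib_0|\preceq r^2(r+d)^{-2-i},
\end{equation}
which gives the bounds on $b$ in $L^\infty$ and in $H^1$.

We next choose a second field $Z$ with the same normal component as $b_0$, but not divergence free. For $s\ge100$ we take $Z=r\dot s\,\chi(10d/\rho)e_\zeta$, which translates the cap and is tangent to the cylinder. For $s\le101$ we take $Z=r\dot s\,Z_s(\cdot/r)$, where $Z_s$ is a smooth compactly supported field with the required normal component. We glue the two by a cutoff in $s$. We then have $|\pt^j\nabla^iZ|\preceq\rho^{1-i}$, with support in a ball of radius $O(\rho)$. Finally we add the time derivative of \eqref{eq:bump} times $\chi(\zeta/\ell)e_\zeta$, all of whose derivatives are $\preceq r^2$.

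The flow $\Theta_t$ of $Z$ issued from $t'$ maps $D_{t'}$ onto $D_t$. Rescale each ball by $\rho(t')$, and note that $\|\nabla^2\Theta\|_{L^3}$ is invariant under this scaling. We find that $\Xi_t=\Psi_t\circ\Theta_t\circ\Psi_{t'}^{-1}$ obeys the required bounds for some $\Lambda\preceq1$, as long as $|t-t'|\le1/\Lambda$.

The fields $(\pt+Z\cdot\nabla)^jb_0$ also satisfy \eqref{eq:b0}. Indeed, where $s\ge101$ and $d\le\rho/10$, the field $b_0$ is $r\dot s$ times a fixed profile which moves with $Z$. Elsewhere $r+d\gtrsim\rho$, so that each derivative $\pt$ or $Z\cdot\nabla$ costs a factor $\preceq1$. This gives the bounds on $a\circ\Xi$ and on $\pt b$. On $[S_1,S_2]$ we have $a=U$, and we take $\Xi_t=\Psi_t\circ\Psi_{S_1}^{-1}$.
\end{proof}

\subsection{Uniform Functional Inequalities}

The proof of the next lemma follows a standard argument for perforated domains \cite{OSY}.

\begin{lemma}\label{lem:korn}
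For all $t$ and all $w\in H^1(\Omega^\ell_t)$,
\[
\|w\|_{L^6}+\|w\|_{H^1}\lesssim\|\D w\|+\|w\| .
\]
There is also $\tilde w\in H^1(\Omega_t^+)$ with $\|\tilde w\|_{H^1(\Omega_t^+)}+\ell^{-1}\|w-\tilde w\|_{L^2(\Omega_t^\ell)}\lesssim\|w\|_{H^1}$.
\end{lemma}

\begin{proof}
Choose levels $0=z_0<\dots<z_m=1+r$ with steps between $\ell/2$ and $2\ell$, such that $z_0,\dots,z_{m-1}$ are at distance at least $\ell/4$ from the level of the tips. Cover the slab by boxes $Q$, each the product of a square of side $3\ell/2$ centred at a lattice point and of an interval $]z_{i-1},z_{i+1}[$.

The sets $Q\cap D_t$ are John domains with a uniform constant. Indeed, from a point near the well we may move radially outwards, and at the same time downwards if we are near the lip or the cap. Since the sections of the well shrink with depth, the distance to the well then grows linearly. The same holds for $Q'=\Psi_t(Q\cap D_t)$. The Korn and Sobolev--Poincar\'e inequalities hold in John domains, with constants depending only on the John constant \cite{Bojarski,DRS}. They give infinitesimal rigid motions $R_Q$ with
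\[
\ell^{-1}\|w-R_Q\|_{L^2(Q')}+\|\nabla(w-R_Q)\|_{L^2(Q')}+\|w-R_Q\|_{L^6(Q')}\lesssim\|\D w\|_{L^2(Q')}.
\]
Overlapping cells share a ball of fluid of radius comparable to $\ell$. So the difference of their rigid motions is bounded in $L^2$, on the full boxes, by $\ell\|\D w\|_{L^2}$ over the two cells. Put $\tilde w=\sum\chi_QR_Q$, where $\chi_Q$ is a partition of unity on $\Omega_t^+$ with $|\nabla\chi_Q|\lesssim1/\ell$. Summing over the cells, we get
\[
\ell^{-1}\|w-\tilde w\|+\|\nabla(w-\tilde w)\|+\|w-\tilde w\|_{L^6}+\|\D\tilde w\|_{L^2(\Omega^+_t)}\lesssim\|\D w\|,
\]
and $\|\tilde w\|_{L^2(\Omega_t^+)}\lesssim\|w\|+\|\D w\|$. It remains to apply the Korn and Sobolev inequalities to $\tilde w$ in the unperforated domain $\Omega_t^+$.
\end{proof}

Let $V_t$ be the space of divergence free $H^1$ fields on $\Omega_t^\ell$ which are tangent to the boundary.

\begin{lemma}\label{lem:poincare}
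For $t\in[S_1,S_2]$ and $w\in V_t$, we have $\|w\|^2\lesssim\ell^{1/3}\|w\|_{H^1}^2$.
\end{lemma}

\begin{proof}
Let $\hat w$ and $\bar w$ be the pull-backs by $\Psi_t$ of the vector fields $w$ and $\tilde w$. Then $\hat w$ is divergence free and tangent to $\partial D_t$. For $r<\zeta<1-2\ell-r$, the section of $D_t$ is $\T^2$ minus discs of radius $r$, and $\hat w_\h$ is tangent to their boundaries. No non-zero constant vector is tangent to a circle. By compactness and scaling, it follows that on each annulus $r<\varrho<2r$ we have $r^{-2}\int|\hat w_\h|^2\lesssim\int|\nabla_x\hat w_\h|^2$. Integration along rays then gives, on the whole section,
\[
\int|\hat w_\h|^2\,dx\lesssim\ell^2\log(\ell/r)\int|\nabla_x\hat w_\h|^2\,dx .
\]
The rest of $D_t$ has volume $O(\ell)$, and there we use the $L^6$ bound of Lemma~\ref{lem:korn}. Altogether $\|\hat w_\h\|\lesssim\ell^{1/3}\|w\|_{H^1}$.

Let $\varphi=\int_0^z\bar w_3\,dz'$. Since $\int_{D_t}\hat w\cdot\nabla\varphi=0$, we have
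\[
\|\hat w_3\|^2=\int_{D_t}\hat w_3(\hat w_3-\bar w_3)-\int_{D_t}\hat w_\h\cdot\nabla_x\varphi\lesssim(\ell+\ell^{1/3})\|w\|_{H^1}^2 .\qedhere
\]
\end{proof}

\subsection{Energy Estimates}

Apply Proposition~\ref{prop:moving} in the double of $\Omega_t^\ell$, with initial velocity $U(T_0)$. Let $u$ be the maximal solution, restricted to $\{y>0\}$. It is smooth, and it equals $U$ on a neighbourhood of $T_0$ which does not depend on $\ell$. For all $\phi\in V_t$,
\begin{equation}\label{eq:weak}
\int_{\Omega^\ell_t}\big((\pt u+u\cdot\nabla u)\cdot\phi+2\nu\,\D u:\D\phi\big)=0 .
\end{equation}
Let $\langle f,\phi\rangle$ be the left hand side of \eqref{eq:weak} with $a$ in place of $u$, and let $\|f\|_*$ be the norm of $f$ in the dual of $V_t$. Put $w=u-a\in V_t$.

\begin{lemma}\label{lem:energy}
If $K$ is large, then for some $c,C>0$ independent of $\ell$,
\begin{equation}\label{eq:energy}
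\frac{d}{dt}\|w\|^2+c\|w\|_{H^1}^2\le C\|w\|^2+C\|f\|_*^2 .
\end{equation}
Moreover $\|f\|_*\lesssim1$ for all $t$, and $\|f\|_*\preceq r^{1/2}$ for $t\notin{}]T_1,T_2[$.
\end{lemma}

\begin{proof}
Taking $\phi=w$ and using the transport formula, we obtain
\[
\frac12\frac{d}{dt}\|w\|^2+2\nu\|\D w\|^2=-\int(w\cdot\nabla a)\cdot w-\langle f,w\rangle .
\]
The integral is $\lesssim\|w\|^2+\|\nabla b\|\,\|w\|_{L^4}^2$, and $\|\nabla b\|\to0$ if $K$ is large. So \eqref{eq:energy} follows from Lemma~\ref{lem:korn}. By \eqref{eq:b}, the terms of $f$ which contain $b$ are $\preceq r^{1/2}$, and the other terms are bounded.

Suppose that $U$ is an unforced solution at time $t$, and extend its pressure smoothly. The momentum equation then holds in $\Omega_t^\ell$ up to an error $O(r)$, supported in the bumps. After an integration by parts, it remains to bound $\int_{\partial\Omega_t^\ell}(\D U\,n)\cdot\phi$. Let $\chi_r$ be the sum of the cutoffs $\chi(\varrho/2r)$ around the wells, transported by $\Psi_t$. Its support $\mathcal Q$ has volume $\preceq r^2$, so
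\[
\Big|\int_{\partial\Omega_t^\ell}\chi_r(\D U\,n)\cdot\phi\Big|=\Big|\int_{\Omega_t^\ell}\dv(\chi_r\,\D U\,\phi)\Big|
\lesssim r^{-1}|\mathcal Q|^{5/6}\|\phi\|_{L^6}+|\mathcal Q|^{1/2}\|\nabla\phi\|\preceq r^{2/3}\|\phi\|_{H^1}.
\]
On the support of $1-\chi_r$, the tangential part of $\D U\,n$ vanishes except on the bumps, where it is $\preceq r^2$. There the trace of $\phi$ is bounded by integrating along the vertical segments of $D_t$.
\end{proof}

To keep $u$ smooth we need a bound in $H^1$. Elliptic estimates are not uniform in $\ell$, so we use instead Ladyzhenskaya's estimate for the time derivative \cite{Lady}.

\begin{lemma}\label{lem:H1}
Suppose that $I=[t',t]$ is $\Lambda$-regular, with $\Lambda\ge2$, and that $\|w\|_{H^1}\le\Lambda$ on $I$. Then, at time $t$,
\[
\|w\|_{H^1}^2\le C_1\|f\|_*^2+C_1\Lambda^{C_2}\|w\|,
\]
where $C_1$ is independent of $\ell$ and $\Lambda$, and $C_2$ is an absolute constant.
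\end{lemma}

\begin{proof}
We write $\Lambda^C$ for any quantity $\lesssim\Lambda^{C}$ with an absolute exponent. Let $J=\det\nabla\Xi$ and $\mathcal P=J^{-1}\nabla\Xi$. The Piola transform, defined by $w\circ\Xi=\mathcal P\hat w$, maps $V_{t'}$ onto $V_t$. The matrices $\mathcal P^{\pm1}$, $\pt\mathcal P$, $\pt^2\mathcal P$ are bounded by $\Lambda^C$ in $L^\infty$, and so are their gradients in $L^3$. By Lemma~\ref{lem:korn} they are multipliers of $H^1$. With $\tilde a=a\circ\Xi$ and $\tilde u=\mathcal P\hat w+\tilde a$, equation \eqref{eq:weak} reads
\begin{equation}\label{eq:pulled}
m_t(\pt\hat w,\phi)+A_t(\hat w,\phi)=R_t(\hat w;\phi),\qquad\phi\in V_{t'},
\end{equation}
where
\begin{gather*}
m_t(\psi,\phi)=\int\mathcal P\psi\cdot\mathcal P\phi\,J,\qquad A_t(\psi,\phi)=2\nu\int\D_\Xi(\mathcal P\psi):\D_\Xi(\mathcal P\phi)\,J,\\
R_t(\hat w;\phi)=-\int\Big(\big[(\pt\mathcal P)\hat w+\pt\tilde a+(\tilde u-\pt\Xi)\cdot\nabla_\Xi\tilde u\big]\cdot\mathcal P\phi+2\nu\,\D_\Xi\tilde a:\D_\Xi(\mathcal P\phi)\Big)J .
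\end{gather*}
Put $\psi=\pt\hat w$ and $e=m_t(\psi,\psi)$. We have $\|\hat w\|_{H^1}\le\Lambda^C$. By H\"older's inequality with exponents $6,2,3$, the forms $A_t(\hat w,\phi)$, $R_t(\hat w;\phi)$ and their derivatives in $t$ at fixed $\hat w$ are bounded by $\Lambda^C\|\phi\|_{H^1}$. Taking $\phi=\psi$ in \eqref{eq:pulled} thus gives
\[
e\le\Lambda^C\|\psi\|_{H^1}.
\]
The derivative of $R_t(\,\cdot\,;\psi)$ at $\hat w$ in the direction $\psi$ is bounded by
\[
\Lambda^C\big(\|\psi\|_{L^4}^2+\|\psi\|_{H^1}\|\psi\|_{L^3}\big)\le\Lambda^C\|\psi\|_{H^1}^{3/2}\|\psi\|^{1/2}.
\]
Now differentiate \eqref{eq:pulled} in time and take $\phi=\psi$. The inequalities of Korn and Young give $\dot e+\Lambda^{-C}\|\psi\|_{H^1}^2\le\Lambda^C(1+e)$, and therefore
\[
\dot e+\Lambda^{-C}e^2\le\Lambda^C .
\]
Since $|I|\ge1/\Lambda$, this Riccati inequality implies $e(t)\le\Lambda^C$, whatever the value of $e(t')$. As $\|w\|^2=m_t(\hat w,\hat w)$, we get $|\frac{d}{dt}\|w\|^2|\le\Lambda^C\|w\|$ at time $t$. We conclude by \eqref{eq:energy}.
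\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
The following bounds hold as long as $u$ exists. On $[T_0,T_1]$, Lemma~\ref{lem:energy} and Gronwall's inequality give $\|w\|\preceq r^{1/2}$. On $[T_1,S_2]$, Lemma~\ref{lem:poincare} improves \eqref{eq:energy}, for small $\ell$, to
\[
\frac{d}{dt}\|w\|^2+c'\ell^{-1/3}\|w\|^2\le C\|f\|_*^2 ,
\]
whence $\|w\|\lesssim\ell^{1/6}$ there. On $[T_2,S_2]$ the right hand side is $\preceq r$, and $\exp(-c'\ell^{-1/3}(S_2-T_2))\lesssim r$. So $\|w(S_2)\|\preceq r^{1/2}$, and by Gronwall's inequality $\|w\|\preceq r^{1/2}$ on $[S_2,T]$.

Fix $M\ge2$, independent of $\ell$, with $C_1\sup\|f\|_*^2\le M^2/2$. Suppose that there is a first time $t$ at which $\|w\|_{H^1}=M$. If $t\in[T_1,S_2]$, we apply Lemma~\ref{lem:H1} on $[S_1,t]$, with $\Lambda\lesssim1$ and $\|w(t)\|\lesssim\ell^{1/6}$. Otherwise we apply it on $[t-1/\Lambda,t]$, with $\Lambda\preceq1$ and $\|w(t)\|\preceq r^{1/2}$. The exponents hidden in $\preceq$ do not depend on $K$, so we may fix $K$ so large that $\Lambda^{C_2}\|w(t)\|\to0$. In both cases $M^2\le M^2/2+o(1)$, which is false for small $\ell$.

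Hence $u$ is bounded in $H^1$, and exists on $[T_0,T]$ by Proposition~\ref{prop:moving}. It solves \eqref{eq:NS} if we take for $\Pext$ a smooth extension of $p+\sigma H-2\nu\,n\cdot\D u\,n$. Finally $\Omega^\ell_T=\Omega(\eta(T))$, and $\|w\|$, $\|b\|$ and $|\Omega_t^\ell\,\triangle\,\Omega(\eta(t))|$ tend to zero with $\ell$, uniformly in $t$.
\end{proof}

\section{Localization of Pressure}\label{sec:local}

We return to the doubled domain. Let $\cD$ be smooth, bounded, connected and symmetric, and suppose that it contains $\{y=0\}$. Then $\Gamma_\omega=\Gamma\cap(\omega\times\R)$ is not empty. We denote by $\cH f$ the harmonic extension to $\cD$ of $f|_\Gamma$.

\subsection{Runge Approximation}

\begin{lemma}\label{lem:runge}
The functions
\[
|\nabla\cH\varphi_1|^2\big|_\Gamma+\varphi_2+c,\qquad\text{with }\varphi_1,\varphi_2\in C_c^\infty(\Gamma_\omega)\text{ even and }c\in\R,
\]
are dense among the even functions of $C^\infty(\Gamma)$.
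\end{lemma}

\begin{proof}
Let $\Gamma_1\Subset\Gamma_\omega$ be open, symmetric and non-empty. The Dirichlet--Neumann operator $N=\partial_n\cH$ is a symmetric pseudodifferential operator on $\Gamma$. We claim that the functions $N\varphi+\varphi'$, with $\varphi,\varphi'\in C_c^\infty(\Gamma_1)$, are dense in $C^\infty(\Gamma)$. Indeed, a distribution $\mu$ which annihilates them satisfies $\mu=N\mu=0$ on $\Gamma_1$. Its harmonic extension is then smooth up to $\Gamma_1$, and has zero Cauchy data there. So this extension vanishes by unique continuation, and $\mu=0$.

Given an even $f$, choose $c$ with $f-c>0$, and approximate $\sqrt{f-c}$ by $N\varphi_1+\varphi'$. By symmetrization we may take $\varphi_1$ and $\varphi'$ even. Let $\xi\in C_c^\infty(\Gamma_\omega)$ be even and equal to $1$ near $\overline{\Gamma_1}$. Near the support of $1-\xi$ both $\varphi_1$ and $\varphi'$ vanish, so that $|\nabla\cH\varphi_1|^2=(N\varphi_1+\varphi')^2$ there. It remains to set $\varphi_2=\xi\,(f-c-|\nabla\cH\varphi_1|^2)$.
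\end{proof}

\subsection{Effect of One Pulse}

\begin{proposition}\label{prop:pulse}
Let $u_0$ be a smooth symmetric divergence free field on $\overline\cD$, let $f\in C^\infty(\Gamma)$ be even, and let $\eps>0$. There are $\tau\in{}]0,\eps[$ and an even $\Pext\in C_c^\infty(]0,\tau[\times\omega\times\R)$ such that the solution with datum $Y(0)=(\id,u_0,\kappa(\id))$ exists on $[0,\tau]$ and satisfies
\[
\sup_{[0,\tau]}\|X-\id\|_{W^2}+\|v\|_{L^1L^6}+|Y(\tau)-Y(0)-(0,\nabla\cH f,0)|<\eps .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:runge}, and since $\nabla\cH$ kills constants, we may assume that $f=|\nabla\phi|^2+\varphi_2$ on $\Gamma$, with $\phi=\cH\varphi_1$. Extend $\varphi_1,\varphi_2$ to even functions in $C_c^\infty(\omega\times\R)$. Let $\lambda\to\infty$, $I=[0,\lambda^{-2}]$ and $s=\lambda^2t$. Primes on $A$ and $\theta$ denote derivatives in $s$.

\emph{Step 1. Approximate solution.} Fix $A,B\in C_c^\infty(]0,1[)$ with $\int A'^2=2$ and $\int B=1$. Let $\theta=\frac14A^2|\nabla\phi|^2+\theta_0$, where the harmonic function $\theta_0$ is defined by
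\[
\theta_0''=B\,\cH\varphi_2-\Big(\frac14(A^2)''+\frac12AA''\Big)\cH(|\nabla\phi|^2),\qquad\theta_0|_{s=0}=\theta_0'|_{s=0}=0 .
\]
Put $\Pi=-\theta''-\frac12AA''|\nabla\phi|^2$. Since $\Delta|\nabla\phi|^2=2|\nabla^2\phi|^2$ and $\int AA''=-2$,
\begin{equation}\label{eq:theta}
\Delta\theta=\tfrac12A^2|\nabla^2\phi|^2,\qquad\Pi|_\Gamma=-B\varphi_2,\qquad\theta'|_{s=1}=\cH f .
\end{equation}
Set
\[
X^a=\id+\lambda^{-1}A\nabla\phi+\lambda^{-2}(\nabla\theta+su_0),
\]
and extend it to a symmetric diffeomorphism of $\M$ close to the identity. We define the control and the approximate solution $\bv^a$ by
\begin{gather*}
\Pext\circ X^a=-\lambda^3A''\varphi_1-\lambda^2B\varphi_2,\\
v^a=\pt X^a,\qquad\varpi^a=-\lambda^3A''\phi+\lambda^2\Pi-\Pext\circ X^a,\qquad k^a=\kappa(X^a).
\end{gather*}
For large $\lambda$ the control has the required support. Below, $O(\lambda^j)$ means $\lambda^j$ times a function which is smooth in $s$ and in space, uniformly in $\lambda$. We have
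\begin{gather*}
\pt v^a=\lambda^3A''\nabla\phi+\lambda^2\nabla\theta'',\\
\nabla_{X^a}\varpi^a+(\nabla P)\circ X^a=-\lambda^3A''\nabla\phi+\lambda^2\nabla\big(\Pi+\tfrac12AA''|\nabla\phi|^2\big)+O(\lambda).
\end{gather*}
So row one of $\cF_P(X^a,\bv^a)$ is $O(\lambda)$. By \eqref{eq:theta}, $\det\nabla X^a=1+O(\lambda^{-3})$ and $\varpi^a|_\Gamma=0$. Hence row two, which is $\pt\det\nabla X^a$, is $O(\lambda^{-1})$, and row four is $O(\lambda)$. Row five vanishes. These rows contribute at most $C\lambda^{1-2/q}$ to the norm in $\F$.

Row three is $O(\lambda)$. We extend it into $\cD$ with the factor $\chi(\lambda\operatorname{dist}(\cdot,\Gamma))$. By scaling, the extension has norm $\lesssim\lambda^{2-1/6-2/q}=\lambda^{-1/24}$ in $\G$. Therefore
\begin{equation}\label{eq:res}
\|\cF_P(X^a,\bv^a)\|_\F\lesssim\lambda^{-1/24},\qquad\|X^a-\id\|_\X\lesssim\lambda^{-7/8}.
\end{equation}

\emph{Step 2. Correction.} We look for a solution $\bv^a+\bv$, $X=X^a+\int_0^tv$, where $\bv$ has zero initial values and lies in the unit ball of $\E(I)$. The equation is
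\begin{equation}\label{eq:fix}
\cL(\id)\bv=-\cF_P(X^a,\bv^a)+(\cL(\id)-\cL(X))\bv+\mathcal B(\bv),
\end{equation}
with $\mathcal B(\bv)=\cF_P(X^a,\bv^a)-\cF_P(X,\bv^a)$. Row two of the right hand side vanishes at $t=0$. By Lemma~\ref{lem:L} and \eqref{eq:res}, the middle term has Lipschitz constant $o(1)$.

Let $\delta$ denote the difference of two quantities associated with two elements of the ball, and take all norms over $[0,t]\subset I$. For a smooth function $m$ of $\nabla X$ we have $\delta m=\tilde m\int_0^t\nabla\delta v$, where $\tilde m$ is bounded in $L^\infty W^1\cap W^{1,q}L^\infty$. Since $t\le\lambda^{-2}$,
\[
\|\pt\delta m\|_{L^qL^6}+\lambda^2\|\delta m\|_{L^qL^6}\lesssim\|\delta v\|_{L^qW^1},\qquad\lambda^2\|\delta m\|_{L^qW^1}\lesssim\|\delta v\|_{L^qW^2}.
\]
Recall that $v^a=O(\lambda)$, while $\pt v^a$, $\varpi^a$ and $\nabla^2P$ are $O(\lambda^3)$. We estimate the terms of $\delta\mathcal B$ as follows.
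\begin{itemize}[nosep]
\item The pressure and the force in row one, and the time derivative of row two, are bounded by $\lambda^3\|\delta m\|_{L^qL^6}+\lambda\|\pt\delta m\|_{L^qL^6}+\lambda^3\|\delta X\|_{L^qL^6}$.
\item The $\G$ norms in rows two and three are bounded by the norm of $\delta m\,\nabla v^a$ in $W^{1,q}L^6\cap L^qW^1$, because this product vanishes at $t=0$.
\item The viscous term in row one, and rows four and five, are bounded by $\lambda\|\delta X\|_{L^qW^2}$.
\end{itemize}
Hence, for every $\gamma>0$ and $\lambda$ large, by interpolation,
\[
\|\delta\mathcal B\|_\F\lesssim\lambda\|\delta v\|_{L^qW^1}+\lambda^{-1}\|\delta v\|_{L^qW^2}\le\gamma\|\delta\bv\|_{\E([0,t])}+C_\gamma\lambda^2\|\delta v\|_{L^qL^6}.
\]
Moreover $\|\delta v(t')\|_{L^6}\le\lambda^{-2(1-1/q)}\|\delta\bv\|_{\E([0,t'])}$, so that
\[
\big(\lambda^2\|\delta v\|_{L^qL^6}\big)^q\le\lambda^2\int_0^t\|\delta\bv\|_{\E([0,t'])}^q\,dt' .
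\]
We fix $\gamma$ small, and then $L$ large, both independent of $\lambda$. For large $\lambda$, \eqref{eq:fix} then defines a contraction with constant $1/2$ for the norm $\sup_te^{-L\lambda^2t}\|\bv\|_{\E([0,t])}$, on the ball of radius $e^{-L}$. By \eqref{eq:res} it maps this ball to itself, and its fixed point satisfies $\|\bv\|_\E\lesssim\lambda^{-1/24}$.

At $\tau=\lambda^{-2}$ we have $X^a=\id+O(\lambda^{-2})$, and $v^a=u_0+\nabla\cH f$ by \eqref{eq:theta}. Since also $\|v^a\|_{L^1L^6}\lesssim\lambda^{-1}$, the proposition follows.
\end{proof}

\subsection{Iterative Scheme}

Consider the solution of Theorem~\ref{thm:local}, with labels taken at time $T_0$. Let $Y^*(t)$ be its datum at time $t$, and $P^*$ its exterior pressure, extended evenly. Let $\cS_{t,s}$ be the evolution of data under $P^*$, and $\cS^0_h$ the unforced evolution during a time $h$. We cover the compact trajectory $Y^*$ by finitely many balls of Proposition~\ref{prop:cauchy}. This gives $\delta_0,L_0>0$ such that, for all $T_0\le s\le t\le T$, the map $\cS_{t,s}$ is defined and $L_0$-Lipschitz on the data within distance $\delta_0$ of $Y^*(s)$.

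\begin{lemma}\label{lem:step}
Decrease $\delta_0$ if necessary. Let $Y=(X_0,v_0,k_0)$ be a smooth datum with $|Y-Y^*(s)|\le\delta_0$. Put $\alpha=-(\nabla\cH P^*(s))\circ X_0$, where the harmonic extension is taken in $X_0(\cD)$. Then, uniformly in $Y$, $s$ and small $h$,
\[
\big|\cS_h^0\big(Y+(0,h\alpha,0)\big)-\cS_{s+h,s}Y\big|\lesssim h^{23/16}.
\]
\end{lemma}

\begin{proof}
Translate time so that $s=0$. Let $\varpi_0=(P^*(0)-\cH P^*(0))\circ X_0$. Then
\[
\varpi_0|_\Gamma=0,\qquad\nabla_{X_0}\varpi_0=(\nabla P^*)(0,X_0)+\alpha,\qquad\dv(\adj(\nabla X_0)\alpha)=0 .
\]
As $X_0$ is close to $X^*(s)$ in $W^2$, the $W^2$ estimate for the Dirichlet problem gives $\|\varpi_0\|_{W^2}+\|\alpha\|_{W^1}\lesssim1$. Mollifying at scale $h^{1/2}$, we get $\alpha_h$ with
\[
h^{-1/2}\|\alpha-\alpha_h\|_{L^6}+h^{-7/16}\|\alpha-\alpha_h\|_{B^{1/8}_{6,q}}+\|\alpha_h\|_{W^1}+h^{1/2}\|\alpha_h\|_{W^2}\lesssim1 .
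\]
Let $(X_1,\bv_1)$ be the solution on $[0,h]$ with datum $Y$ and pressure $P^*$. Set
\[
z=(h-t)\alpha_h,\qquad\tilde\bv=\bv_1+(z,\varpi_0,0),\qquad\tilde X=X_1+\int_0^tz .
\]
Note that $23/16=1/2+1/q$. We have
\[
\|\tilde X-X_1\|_\X+\|z\|_{L^qW^2}+\|\nabla z\|_\G\lesssim h^{23/16}.
\]
The inequality $\|v\|_{W^1}^2\lesssim\|v\|_{W^2}\|v\|_{L^6}$ gives $\|\tilde v\|_{L^qW^1}\lesssim h^{1/(2q)}$, and $\|\tilde X-X_0\|_{L^\infty W^1}\lesssim h^{1/2}$. By Lemma~\ref{lem:L}, up to $O(h^{23/16})$ in $\F$, the residual $\cF_G(\tilde X,\tilde\bv)$ of the unforced system equals
\[
\cL(\tilde X)(z,\varpi_0,0)-((\nabla P^*)(t,X_1),0,0,0,0).
\]
Row one is $\alpha-\alpha_h+O(h^{1/2})=O(h^{1/2})$ in $L^\infty L^6$. The time derivative of row two is the divergence of
\[
(\pt\adj\nabla\tilde X)z+\adj(\nabla X_0)\alpha-\adj(\nabla\tilde X)\alpha_h,
\]
whose norm in $L^qL^6$ is $\lesssim h^{1+1/(2q)}+h^{1/2+1/q}$. The remaining norms are bounded by $\|z\|_{L^qW^2}+\|\nabla z\|_\G$. So the residual is $O(h^{23/16})$.

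Finally $\tilde v(0)-(v_0+h\alpha)$ is $O(h^{23/16})$ in $B^{1/8}_{6,q}$, and $z(h)=0$. We conclude by \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Divide $[T_0,T]$ by points $t_j$ with a small step $h$. Suppose that the control and a smooth solution have been constructed up to $t_j$, and that the datum $Y_j$ at this time satisfies $|Y_j-Y^*(t_j)|\le\delta_0$. After a smooth change of labels, we apply Proposition~\ref{prop:pulse} at $Y_j$ with $f=-hP^*(t_j)$. We then switch the control off until $t_{j+1}$. The pulse may be taken as short and as accurate as we please, and the unforced evolution is continuous in the datum and in time. By Lemma~\ref{lem:step} we can thus arrange that
\[
|Y_{j+1}-\cS_{t_{j+1},t_j}Y_j|\le Ch^{23/16},
\]
with $C$ independent of $j$ and $h$. The control vanishes near each $t_j$. So the solution is smooth near $T_0$ by uniqueness, and up to $t_{j+1}$ by Lemma~\ref{lem:smooth}. By telescoping,
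\[
|Y_{j+1}-Y^*(t_{j+1})|\le\sum_{i\le j}\big|\cS_{t_{j+1},t_{i+1}}Y_{i+1}-\cS_{t_{j+1},t_{i+1}}\cS_{t_{i+1},t_i}Y_i\big|\le L_0C(T-T_0)h^{7/16}.
\]
For small $h$ this bound keeps all the data involved within distance $\delta_0$ of $Y^*$, and the induction continues up to $T$.

Outside the pulses, \eqref{eq:stab} gives $|Y(t)-Y^*(t)|=o(1)$ uniformly as $h\to0$. During the pulses, the variation of $X$ in $W^2$ and the total of $\|v\|_{L^1L^6}$ are as small as we wish. Since $W^2\subset C^1$ and $B^{1/8}_{6,q}\subset L^6$, the theorem follows.
\end{proof}

\section{Theorems~\ref{thm:comb} and~\ref{thm:local} Imply Theorem~\ref{thm:main}}\label{sec:end}

We first explain how to glue motions. To a state we associate $m(x,z)=\eta(x)\,u_\h(x,z\eta(x))$, for $0\le z\le1$. The pair $(\eta,m)$ determines the state, since $u_3=-\int_0^y\dv_xu_\h$. The kinematic condition becomes the linear equation
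\[
\pt\eta+\dv_x\int_0^1m\,dz=0 .
\]
Hence two motions $(\eta^a,m^a)$ and $(\eta^b,m^b)$ of equal volume are glued by a cutoff $\xi(t)\in[0,1]$ through
\begin{equation}\label{eq:glue}
\eta=\xi\eta^a+(1-\xi)\eta^b,\qquad m=\xi m^a+(1-\xi)m^b-\dot\xi\,\nabla\Delta^{-1}(\eta^a-\eta^b).
\end{equation}
Every state is the value at a given time of a motion defined for all times: multiply its $m$ by a cutoff in time with small support, and integrate the equation for $\eta$. By \eqref{eq:glue}, any two states of equal volume are then joined by a motion. So we may assume that $(\eta_*,u_*)$ is given.

Let $\tau$ be small. By Proposition~\ref{prop:cauchy} and Lemma~\ref{lem:smooth}, there is an unforced solution on $[0,3\tau]$ which starts from $(\eta_0,u_0)$, and one on $[T-3\tau,T]$ which starts from $(\eta_1,u_1)$ at time $T-3\tau$. Both are smooth after their initial time. As $\tau\to0$, their surfaces are graphs which converge in $C^1$, and their velocities converge in $L^2$, to those of their initial states. Also $\int\|u\|_{H^1}dt\to0$ for both.

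Using monotone cutoffs, we glue the first solution to $(\eta_*,u_*)$ on $[2\tau,3\tau]$, and we glue $(\eta_*,u_*)$ to the second solution on $[T-2\tau,T-\tau]$. Call the result $(\eta,U)$. On these two intervals we have $\|U\|\lesssim\|m\|_{H^1}$, and the last term of \eqref{eq:glue} contributes at most $C\sup_t\|\eta^a-\eta^b\|$ to $\int\|m\|_{H^1}dt$. Therefore, as $\tau\to0$,
\[
\sup_t\|\eta-\eta_*\|_{C^1}+\int_0^T\|U-u_*\|\,dt+\|U(T)-u_1\|\longrightarrow0 .
\]

We fix $\tau$ and use no control on $[0,\tau]$. We apply Theorem~\ref{thm:comb} with $T_0=\tau$, $T_1=2\tau$, $T_2=T-\tau$, and then Theorem~\ref{thm:local} to the solution so obtained. The final surface is parametrized by a map which is $C^1$-close to a parametrization of the graph of $\eta(T)$. It is therefore the graph of a function close to $\eta(T)$ in $C^1$. Adding the three errors gives (2) and \eqref{eq:track}. This proves Theorem~\ref{thm:main}. \qed

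\appendix

\section{Some Parabolic Problems}\label{app}

We use the notation of Section~\ref{sec:reform}.

\begin{theorem}[Shibata]\label{thm:MR}
Let $\cD$ be a smooth bounded domain and $|I|\le1$. Let $f\in\F$, $v_0\in B^{1/8}_{6,q}$ and $k_0\in B^{-5/48}_{6,q}(\Gamma)$, with $\dv v_0=f_2(0)$. Then the problem
\[
\begin{cases}
\pt v-2\nu\dv\D v+\nabla\varpi=f_1,\quad\dv v=f_2&\text{in }\cD,\\
(\D v\,n)_{\tan}=f_3,\quad\varpi+\sigma k-2\nu\,n\cdot\D v\,n=f_4&\text{on }\Gamma,\\
\pt k-(\Delta_\Gamma-1)(v\cdot n)=f_5&\text{on }\Gamma,
\end{cases}
\]
with $(v,k)(0)=(v_0,k_0)$, has a unique solution in $\E$. It satisfies $\|\bv\|_\E\le C(\|f\|_\F+|(0,v_0,k_0)|)$, with $C$ independent of $I$.
\end{theorem}

This is the maximal regularity theorem of \cite[Section 4.1]{Shibata} for the Stokes problem with surface tension, with exponent $6$ in space and $q$ in time, written for the height function $(\Delta_\Gamma-1)^{-1}k$. No compatibility is required on $\Gamma$, because $2-2/q<1/6$. The term $f_4$ needs no time regularity, since an extension of it can be subtracted from $\varpi$. To see that $C$ is uniform, subtract a lifting of the initial values, then extend $f_2$ by reflection at the right end of $I$ and the other data by zero. The theorem is stated in \cite{Shibata} for domains of $\R^3$. Its proof is by localization, and applies without change to bounded domains of the flat manifold $\M$.

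\begin{proposition}\label{prop:moving}
Let $\Omega_t$, $t\in[t_0,t_1]$, be a smooth family of smooth bounded connected domains of constant volume. Consider the Navier--Stokes equations in $\Omega_t$, with $u\cdot n=V_n$ and $(\D u\,n)_{\tan}=0$ on the boundary. Every divergence free $u(t_0)\in H^1$ with $u(t_0)\cdot n=V_n$ generates a unique maximal solution which is locally in $C_tH^1\cap L^2_tH^2\cap H^1_tL^2$. This solution is smooth for $t>t_0$, and it exists up to $t_1$ if its $H^1$ norm stays bounded.
\end{proposition}

This is the classical local theory. After subtraction of a smooth lifting of $V_n$ and a Piola transform, the problem takes the form \eqref{eq:pulled} on a fixed smooth domain, with smooth coefficients. Galerkin's method and differentiation in time then apply as in \cite{Lady}, with the elliptic estimates of \cite{SS} for the slip condition. We use no uniformity with respect to the domain in this statement.

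\begin{thebibliography}{99}
\bibitem{AS} A. Agrachev, A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).
\bibitem{Alazard} T. Alazard, Stabilization of the water-wave equations with surface tension, \emph{Ann. PDE} 3 (2017).
\bibitem{ABH} T. Alazard, P. Baldi, D. Han-Kwan, Control of water waves, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem{Allaire} G. Allaire, Homogenization of the Navier--Stokes equations with a slip boundary condition, \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{Angenent} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh A} 115 (1990).
\bibitem{Beale} J. T. Beale, Large-time regularity of viscous surface waves, \emph{Arch. Ration. Mech. Anal.} 84 (1984).
\bibitem{Bojarski} B. Bojarski, Remarks on Sobolev imbedding inequalities, Lecture Notes in Math. 1351, Springer, 1988.
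\bibitem{CM} D. Cioranescu, F. Murat, Un terme \'etrange venu d'ailleurs, \emph{Coll\`ege de France Seminar} II, Pitman, 1982.
\bibitem{Coron} J.-M. Coron, On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions, \emph{ESAIM Control Optim. Calc. Var.} 1 (1996).
\bibitem{CMS} J.-M. Coron, F. Marbach, F. Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem{DRS} L. Diening, M. R\r{u}\v{z}i\v{c}ka, K. Schumacher, A decomposition technique for John domains, \emph{Ann. Acad. Sci. Fenn. Math.} 35 (2010).
\bibitem{DZ} Q. Ding, J.-C. Zhao, Stabilization of gravity-capillary water waves with constant vorticity, arXiv:2611.02570.
\bibitem{GH} O. Glass, T. Horsin, Approximate Lagrangian controllability for the 2-D Euler equation, \emph{J. Math. Pures Appl.} 93 (2010).
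\bibitem{GKS} O. Glass, J. Kolumb\'an, F. Sueur, External boundary control of the motion of a rigid body immersed in a perfect two-dimensional fluid, \emph{Anal. PDE} 13 (2020).
\bibitem{HP} E. Haus, S. Pasquali, Controllability for 2D water waves: effects of bottom topography and constant vorticity, arXiv:2609.09014.
\bibitem{Kahane} C. Kahane, On the spatial analyticity of solutions of the Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 35 (1969).
\bibitem{Kolumban} J. Kolumb\'an, Control at a distance of the motion of a rigid body immersed in a two-dimensional viscous incompressible fluid, arXiv:1807.06885.
\bibitem{Lady} O. A. Ladyzhenskaya, \emph{The Mathematical Theory of Viscous Incompressible Flow}, Gordon and Breach, 1969.
\bibitem{LSZ} J. Liao, F. Sueur, P. Zhang, Smooth controllability of the Navier--Stokes equation with Navier conditions. Application to Lagrangian controllability, arXiv:2004.04358.
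\bibitem{MV} M. Meyries, M. Veraar, Pointwise multiplication on vector-valued function spaces with power weights, \emph{J. Fourier Anal. Appl.} 21 (2015).
\bibitem{Moser} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem{OSY} O. A. Oleinik, A. S. Shamaev, G. A. Yosifian, \emph{Mathematical Problems in Elasticity and Homogenization}, North-Holland, 1992.
\bibitem{Shibata} Y. Shibata, $\mathcal R$ boundedness, maximal regularity and free boundary problems for the Navier--Stokes equations, in \emph{Mathematical Analysis of the Navier--Stokes Equations}, Lecture Notes in Math. 2254, Springer, 2020; arXiv:1905.12900.
\bibitem{SS} V. A. Solonnikov, V. E. \v{S}\v{c}adilov, On a boundary value problem for a stationary system of Navier--Stokes equations, \emph{Proc. Steklov Inst. Math.} 125 (1973).
\bibitem{WY} L. Wan, J. Yang, Exact controllability of two-dimensional hydroelastic waves, arXiv:2603.01646.
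\bibitem{Zhu} H. Zhu, Control of three dimensional water waves, \emph{Arch. Ration. Mech. Anal.} 236 (2020); arXiv:1712.06130.
\end{thebibliography}

\end{document}
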